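\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loglap}{L_{\Delta}}
\newcommand{\dd}{\,\bar d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rr}{\mathfrak r}
\newcommand{\pt}{\mathsf d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{center}
{\bf\large An Asymptotic Faber--Krahn Inequality for the Higher Eigenvalues\\ of the Logarithmic Laplacian}
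\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the problem of maximizing the Dirichlet counting function of the logarithmic Laplacian among open subsets of $\R^N$ of given measure. We show that at every energy the ball minimizes the deficit in Weyl's law, up to a factor which tends to $1$ as $N\to\infty$. The factor is uniform in the energy and in the set, and no regularity is assumed. We identify the extremal profile as an explicit series over the zeros of the Airy function. This yields the optimal $k$-th eigenvalue, with its sharp correction to the Weyl value, for all $k\ge(c\sqrt N)^N$. The same profile governs the fractional Laplacians of all orders $s\in(0,1]$.
\end{abstract}

\section{Introduction and main results}

The logarithmic Laplacian $\loglap$ is the operator with symbol $2\log|\xi|$. Chen and Weth \cite{CW} constructed its Dirichlet eigenvalues $\lambda_k^L(\Omega)$ on a bounded set $\Omega\subset\R^N$. They related $\lambda_1^L$ to the first eigenvalue of $(-\Delta)^s$ as $s\to0$ and deduced that balls minimize $\lambda_1^L$ at given measure. It is natural to ask what remains of this Faber--Krahn inequality for the higher eigenvalues. Put
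$$
n_L(\Omega,\lambda)=\#\{k:\lambda_k^L(\Omega)<\lambda\},\qquad W(\lambda)=(2\pi)^{-N}|B_1||\Omega|e^{N\lambda/2}.
$$
Laptev and Weth \cite{LW} proved that $n_L/W\to1$ as $\lambda\to\infty$ and that $n_L\le eW$ for all $\lambda$. The factor $e$ cannot be replaced by $1$ in all dimensions, since P\'olya's inequality \cite{Po} fails for small $s$ when $N=1,2$, see \cite{KLS,F}. For $-\Delta$, P\'olya's inequality is known for tiling domains \cite{Po}, balls \cite{FLPS} and simply connected planar domains \cite{TW}, among others.

The question of optimal shapes is finer than P\'olya's inequality, because it concerns the size of the deficit $W-n_L$. Rearrangement controls heat traces \cite{Lu,BLL}, and asymptotic optimality of balls has been studied for Riesz means, see \cite{FL}. Such averages do not control the counting function at a prescribed energy to the accuracy of the deficit.

The purpose of the present paper is to determine the smallest possible deficit when the dimension is large. Let $-\alpha_1>-\alpha_2>\dots$ be the zeros of the Airy function and
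\begin{equation}\label{airy}
\cA(a)=\sqrt{2\pi}\,a\,e^{-a^2/24}\sum_{n\ge1}\exp\bigl(-2^{-1/3}a^{2/3}\alpha_n\bigr),\qquad a>0.
\end{equation}
We shall see that $\cA$ decreases from $1$ to $0$ and that $1-\cA(a)\sim\sqrt{\pi/8}\,a$ as $a\to0$. Up to the factor $e^{-a^2/24}$, it is the Laplace transform of the Brownian excursion area, see \cite{J}.

\begin{theorem}\label{main}
For every $\eps>0$ there is $N_0$ with the following property. Let $N\ge N_0$, let $\Omega\subset\R^N$ be a nonempty bounded open set, let $B_R$ be the ball of the same measure, and let $\lambda\in\R$. Put $a=N^{3/2}e^{-\lambda/2}/R$. Then
\begin{align}
W(\lambda)-n_L(\Omega,\lambda)&\ge(1-\eps)\bigl(1-\cA(a)\bigr)W(\lambda),\label{main1}\\
W(\lambda)-n_L(B_R,\lambda)&\le(1+\eps)\bigl(1-\cA(a)\bigr)W(\lambda).\label{main2}
\end{align}
Both inequalities also hold for $\#\{k:\lambda_k^s<e^{s\lambda}\}$ in place of $n_L$, where $\lambda^s_k$ are the Dirichlet eigenvalues of $(-\Delta)^s$ and $0<s\le1$.
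\end{theorem}

The errors are relative to the deficit. They remain meaningful at arbitrarily high energy, where the deficit is a vanishing fraction of $W$. To express the theorem in terms of eigenvalues, define $w_k$ by $W(w_k)=k$, and let
$$
a_k=N^{3/2}e^{-w_k/2}/R=(e+o(1))\sqrt N\,k^{-1/N}.
$$

\begin{corollary}[Faber--Krahn inequality for higher eigenvalues]\label{cor}
Let $c>0$. As $N\to\infty$, uniformly for $k\ge(c\sqrt N)^N$,
$$
\inf_{|\Omega|=|B_R|}\lambda_k^L(\Omega)-w_k=(1+o(1))\,\frac2N\log\frac1{\cA(a_k)}=(1+o(1))\bigl(\lambda_k^L(B_R)-w_k\bigr).
$$
The same holds for $s^{-1}\log\lambda_k^s$, uniformly in $0<s\le1$.
\end{corollary}

\begin{remark}{\rm
In particular, \eqref{main1} gives P\'olya's inequality $\lambda_k^L>w_k$ for every $k\ge1$ when $N$ is large. Optimality of the ball is only asymptotic. We do not claim that it is an exact minimizer, and we do not obtain an explicit $N_0$. Theorem~\ref{bridge} below gives a stronger bound which depends on the shape of $\Omega$.}
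\end{remark}

Let us describe the proof. We show that the counting function can be replaced by a Gaussian trace, to which rearrangement applies, at a cost which is small compared with the boundary term. The main difficulty is to exclude oscillations of the counting function. We write it as the phase of a determinant and add absorption in one momentum sector at a time. Each step is compared with a model in which all waves travel in the same direction. The comparison is accurate if the set varies slowly in the first few coordinates. Small holes violate this condition, and we treat them by a bilinear estimate which uses the curvature of the sphere.

Several ingredients are adaptations of known ideas. The resolvent bounds follow Jensen, Mourre and Perry \cite{JMP}. The rotation in Section~\ref{sec4} is the one from Whitehead's lemma in $K$-theory. The bilinear estimate is of Morawetz type, cf.\ \cite{PV}. We also use sum rules in the spirit of Harrell and Stubbe \cite{HS}, Pleijel's formula \cite{Pl} and Berezin's convexity argument \cite{Be}.

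Section~\ref{sec2} collects basic estimates, and Section~\ref{sec3} sets up the determinants and resolvents. Section~\ref{sec4} treats the sector steps and Section~\ref{sec5} the bilinear estimate. In Section~\ref{sec6} we compare the counting function with a Gaussian trace. In Section~\ref{sec7} we analyze the ball and prove the main results.

Throughout, $D=-i\nabla$ and $\dd\xi=(2\pi)^{-N}d\xi$. A function of $\xi$ is identified with its Fourier multiplier, and $\pt_x$ is the point mass at $x$. For operators, $\|\cdot\|_2$ is the Hilbert--Schmidt norm and $n(K>\sigma)$ is the number of eigenvalues above $\sigma$. Constants $c,C$, and those implicit in $\lesssim$, do not depend on $N$ or $\Omega$, and $N$ is always large.

\section{Basic properties}\label{sec2}

By scaling we may take $\lambda=\log N$. In Sections~\ref{sec2}--\ref{sec6} we fix an integer $M\ge5$, on which constants may depend. We work along an arbitrary sequence of dimensions $N\to\infty$ and sets $\Omega=\Omega_N$, so all terms $o(1)$ are uniform in $\Omega$. Put
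$$
\chi=1_\Omega,\quad \omega=(2\pi)^{-N}|B_{\sqrt N}|,\quad W=\omega|\Omega|,\quad
\delta_0=\int\min(1,|\eta|^2)|\hat\chi(\eta)|^2\dd\eta,\quad\delta=\omega\delta_0 .
$$

Let $\ell(\xi)=(|\xi|^2-N)/2$. Fix a smooth function $u$ with $u(t)=t/(M+1)$ for $t\le2$, with $u'=2$ for large $t$, and with $0\le u''\le u'^2$. Thus $u$ and $e^{-u}$ are convex. Define
$$
g(\xi)=N|\xi|^{-2}e^{-u(\ell(\xi))},\qquad g_s(\xi)=g(e^{s/N}\xi),\qquad q=\sigma/g_s ,
$$
where $s$ and $\log\sigma$ stay in a fixed bounded set. (Until Section~\ref{sec7}, $s$ is a dilation parameter.)

The image of $\omega^{-1}\dd\xi$ under $\ell$ has density $(1+2t/N)^{N/2-1}\le e^{t+1}$. Hence the measure $\mm=\omega^{-1}e^{-\ell-|\ell|/4}\dd\xi$ has bounded mass, and $\ell$ and $\sqrt N/|\xi|$ have bounded moments of each order. The marginal of $\mm$ in any $m\le N/2$ orthonormal coordinates is at most $C$ times the standard Gaussian. This follows from Stirling's formula and the bound $C/\sqrt N$ for the density of a $\chi^2$ variable with $N-m$ degrees of freedom. Moreover,
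\begin{equation}\label{dom}
(g_s+g_s^4)\dd\xi\lesssim\omega\,(1+N/|\xi|^2)^4\,\mm .
\end{equation}
Convexity of $u$ gives $u(\ell(\xi))+u(\ell(\xi+\eta))\ge2u(\ell(\xi+\eta/2)+|\eta|^2/8)$. By Cauchy--Schwarz it follows that
\begin{equation}\label{decay}
\int g(\xi)g(\xi+\eta)\,h\dd\xi\lesssim\omega e^{-|\eta|^2/16}
\end{equation}
for every fixed polynomial $h$ in $|\xi\cdot\eta|/|\eta|$, $N/|\xi|^2$ and $N/|\xi+\eta|^2$.

We next define the sectors. Fix an even $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. For $T\ge1$ put $\zeta_T(t)=\zeta(t/T)-\zeta(2Tt)$ and $\zeta_T^\pm=\zeta_T1_{\pm t>0}$. For $i\ge1$, let $j(i)\in\{1,\dots,N\}$ be congruent to $i$ modulo $N$, and let $T_i=2i^{20}$ and $m_i=\min(i-1,\lfloor N/4\rfloor)$. Set
$$
\pi_i^\pm=\zeta^\pm_{T_i}(\xi_{j(i)})\prod_{l<i}\bigl(1-\zeta_{T_l}(\xi_{j(l)})\bigr),\qquad
\Theta_i^\pm=\zeta^\pm_{2T_i}(\xi_{j(i)})\prod_{l=i-m_i}^{i-1}\bigl(1-\zeta_{T_l/2}(\xi_{j(l)})\bigr).
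$$
Then $\sum\pi_i^\pm=1$ on $\R^N\setminus\{0\}$, and $\Theta_i^\pm=1$ on the support of $\pi_i^\pm$.

We write $\eps_i=(C/i)^{m_i}$, where $C$ may change from line to line. The support of $1-\zeta_{T/2}$ has Gaussian measure $O(1/T)$. So the support of $\Theta_i^\pm$ has $\mm$-measure $O(\eps_i^{20})$. For fixed $c,C>0$,
\begin{equation}\label{tail}
\sum_{i>n}i^C\eps_i^c\to0\quad\text{as $n\to\infty$, uniformly for large $N$.}
\end{equation}

Let $R_i^\pm$ be the rotation of $\mathbb C^2$ by the angle $\frac\pi2\Theta_i^\pm$. By dilation invariance, the convolution kernel of $(1-\zeta_T)^k$ is a measure of mass at most $Ck$, uniformly in $T$. Expanding the exponential series, we find that the kernel $\check R_i^\pm$ satisfies $\int(1+|y|^2)\,d|\check R_i^\pm|\lesssim i^C(Ci)^{m_i}$. Summing with suitable weights, we obtain a symmetric measure $\mu\ge0$ with $\int(1+|y|^2)\,d\mu\le\frac14$ such that
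\begin{equation}\label{mu}
|\check R_i^\pm|\le L_i\,\mu,\quad L_i=Ci^C(Ci)^{m_i},\qquad
\bigl|(\zeta^\pm_{2T_i}(\xi_j))^\vee\bigr|\le Ci^C\mu\quad(j\le\min(i,N)).
\end{equation}

We call a function $Q$ \emph{admissible} with constant $\Lambda$ if $v:=-\Im Q>0$ and
$$
\|Q\|_\infty\le\Lambda,\quad\|Q-\chi\|_1\le\Lambda\delta_0,\quad\mu*v\le v,\quad\int|Q(x)-Q(x-y)|\,d\mu(y)\le\Lambda v(x).
$$
These conditions are convex, and all but the second are translation invariant. Constants below may depend on $\Lambda$.

\begin{lemma}\label{layer}
After a permutation of the coordinates, there is a function $w$ with $0<w\lesssim1$ and $\|w\|_1\lesssim\delta_0$ such that $\chi+zw$ is admissible, locally uniformly for $\Im z<0$, and
\begin{equation}\label{slow}
\int\eta_j^2\bigl(|\hat\chi|^2+|\hat w|^2\bigr)e^{-|\eta|^2/16}\dd\eta\lesssim\delta_0/N\qquad\text{for }j\le N/2.
\end{equation}
\end{lemma}

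\begin{proof}
Let $\bar\chi=e^\Delta\chi$ and $w_*=|\chi-\bar\chi|^2+|\nabla\bar\chi|^2$. Then $0<w_*\lesssim1$, and $\|w_*\|_1\lesssim\delta_0$ by Plancherel. The integrals in \eqref{slow}, with $w_*$ in place of $w$, have sum $O(\delta_0)$ over $j\le N$. We number the coordinates so that they increase with $j$. Since $\chi$ is an indicator function,
$$
|\chi(x)-\chi(x-y)|\le3\Bigl(w_*(x)+w_*(x-y)+|y|^2\int_0^1w_*(x-ty)\,dt\Bigr).
$$
The $\mu$-integral of the right side is $3\,\tilde\mu*w_*$ for a measure $\tilde\mu\ge\mu$ of mass at most $\frac12$. Take $w=\sum_{k\ge0}\tilde\mu^{*k}*w_*$. Then $\tilde\mu*w\le w$, $w\ge w_*$ and $|\hat w|\le2|\hat w_*|$.
\end{proof}

Since $\|\chi-\chi(\cdot-y)\|_1=\|\chi-\chi(\cdot-y)\|_2^2$, this quantity is $\lesssim(1+|y|^2)\delta_0$ for all $y$. By \eqref{slow}, it also satisfies
\begin{equation}\label{transl}
\|\chi-\chi(\cdot-y)\|_1\lesssim(1+n|y|^2/N)\,\delta_0\qquad\text{for }y\in\operatorname{span}(e_1,\dots,e_n),\ n\le N/2.
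\end{equation}

For a multiplier $a$, put $\tn a=\sup_{|e|=1}\sum_{r=2,4}\bigl(\omega^{-1}\int(|a|^r+|\partial_ea|^r)\dd\xi\bigr)^{1/r}$.

\begin{lemma}\label{hankel}
If $Q$ is admissible, then $\||Q-1|^{1/2}a\chi\|_2\lesssim\sqrt\delta\,\tn a$ and
$$
\|a(Q-1)a'\chi\|_2+\|aQa'(1-\chi)\|_2\lesssim\sqrt\delta\,\tn a\,\tn{a'} .
$$
The same holds for $\bar Q$.
\end{lemma}

\begin{proof}
We have $\|[\chi,a]a'\|_2^2=\int|\hat\chi(\eta)|^2\int|a(\xi+\eta)-a(\xi)|^2|a'(\xi)|^2\dd\xi\dd\eta\lesssim\delta\tn a^2\tn{a'}^2$. The same bound holds for $\|[\chi,aa']\|_2^2$, and $\|[\chi,a]\|_2^2\lesssim\delta\tn a^2$. This proves the claims with $\chi$ in place of $Q$. The difference is handled in the same way, using $\|Q-\chi\|_1+\|Q-\chi\|_2^2\lesssim\delta_0$.
\end{proof}

\section{Functional analytic framework}\label{sec3}

In this section we introduce the determinants and prove uniform resolvent bounds. Let $Q$ be admissible. Let $p$ be a symbol with $0\le\arg p\le\pi/2$ and $b:=|p|^{-1/2}\in L^2$. Then $bQb$ is trace class. The operator $A=p/|p|-bQb$ has positive definite imaginary part and Fredholm index zero, so it is invertible. We write $G=bA^{-1}b=(p-Q)^{-1}$, acting on distributions $f$ with $bf\in L^2$. Taking imaginary parts gives
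\begin{equation}\label{ward}
\|v^{1/2}Gf\|^2,\ \|v^{1/2}G^*f\|^2\le|\Im\langle f,Gf\rangle|,\qquad\|v^{1/2}Gv^{1/2}\|\le1 .
\end{equation}
If a multiplier $R$ satisfies $|\check R|\le L\mu$, then Schur's test and admissibility give
\begin{equation}\label{schur}
\|v^{1/2}Rh\|\lesssim L\|v^{1/2}h\|,\qquad|\langle h',[Q,R]h\rangle|\lesssim L\|v^{1/2}h\|\|v^{1/2}h'\| .
\end{equation}

Define
$$
\cN(p,Q)=\frac1\pi\Im\log\det\Bigl(\frac{|p|}{p}A\Bigr),\qquad
\cD(p,Q)=\cN(p,Q)-\frac{|\Omega|}\pi\int\arg(1-1/p)\dd\xi .
$$
The logarithm is continued from $0$ along $tQ$, $0\le t\le1$, and $\arg\in[0,\pi]$. The derivative of $\cD$ along $Q+t\nu$ is $-\frac1\pi\Im\Tr(\nu G)$. Its derivative along $pe^{t\phi}$ is $\frac1\pi\Im X(\phi)$, where
$$
X(\phi)=\Tr(\phi GQ)-|\Omega|\int\frac{\phi}{p-1}\dd\xi .
$$
The determinant is unchanged when $p$ is translated, because $Q$ commutes with $e^{ihx_j}$. For the nonreal symbols $p_\tau$ below, this gives $X(\partial_j\log p)=0$.

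We shall use the symbols $p=qe^{i\alpha}$, where $\alpha$ is a partial sum of $\frac\pi4(\pi_1^++\pi_1^-+\pi_2^++\dots)$. We say that $p$ has \emph{stage} $i_0$ if only indices up to $i_0$ occur. The symbol $q$ itself has stage $0$.

Given $j\le\min(i,N)$ and a sign, we associate with $p$ a one-way model $p^\flat$. We describe the sign $+$; the other is obtained by reflection. Let $T=T_i$. Choose smooth functions $\varkappa:\R\to[\frac1{16T},16T]$ and $\varpi\ge0$ with the following properties: $\varkappa(t)=t$ and $\varpi(t)=0$ on $[\frac1{8T},8T]$, $|t|-16T\le\varpi(t)\le|t|$, and the derivatives are bounded by powers of $T$. Let $\xi^\flat$ be $\xi$ with $\xi_j$ replaced by $\varkappa(\xi_j)$, and put
$$
p^\flat(\xi)=q(\xi^\flat)e^{\varpi(\xi_j)+i\alpha^\flat},\qquad
\alpha^\flat=\zeta^+_{4T}(\xi_j)\,\alpha+\tfrac\pi4\bigl(1-\zeta^+_{4T}(\xi_j)\bigr).
$$
Thus $p^\flat=p$ on the support of $\zeta^+_{2T}(\xi_j)$. Let $\mm^\flat$ be obtained by evaluating the density of $\mm$ at $\xi^\flat$ and multiplying by $e^{-\varpi}$. Put $I=i+i_0$. The mass and moment bounds, the marginal bounds in coordinates other than $\xi_j$, and \eqref{dom} hold for $\mm^\flat$ and $1/|p^\flat|$ up to factors $I^C$.

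The derivatives $\partial_j^k\log p^\flat$, $1\le k\le6$, are $O(I^C)$. One more derivative in a unit direction $e$ costs a factor $I^C(1+|e\cdot\xi^\flat|)$. At each point, either $\alpha^\flat=\pi/4$ or $\partial_j\log|p^\flat|\ge c/T$. Hence, for $0<\tau\le cI^{-C}$, the symbol
$$
p_\tau=\exp\sum_{k=0}^5\frac{(i\tau)^k}{k!}\partial_j^k\log p^\flat
$$
satisfies $|p_\tau|\asymp|p^\flat|$ and $cI^{-C}\tau\le\arg p_\tau\le\pi/2$. Consequently $\|A_\tau^{-1}\|\lesssim I^C/\tau$. Moreover,
\begin{equation}\label{dbar}
r_\tau:=(\partial_\tau-i\partial_j)\log p_\tau\ \text{ is a constant multiple of }\ \tau^5\partial_j^6\log p^\flat .
\end{equation}

\begin{lemma}\label{model}
Let $p$ and $p'=pe^{i\pi\pi_i^\pm/4}$ be consecutive symbols, and let $p^\flat,p'^\flat$ be their models for $(j(i),i,\pm)$.
\begin{enumerate}
\item[(i)] We have $|\cD(p^\flat,Q)-\cD(p'^\flat,Q)|\lesssim i^C\eps_i^c\,\delta$.
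\item[(ii)] Replacing $\sigma$ by $\sigma'$ changes $\cD(p^\flat,Q)$ and $\cD(p'^\flat,Q)$ by $O(i^C|\sigma-\sigma'|^c\delta)$, and changes $\cD(qe^{i\pi/4},Q)$ by $O(|\sigma-\sigma'|\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\|\phi\|_\flat=\sup_{|e|=1}\||\phi|+|\partial_e\phi|\|_{L^8(\mm^\flat)}$. We claim that, for the symbol $p_\tau$,
\begin{equation}\label{szego}
|X(\phi)|\lesssim i^C\tau^{-5}\,\delta\,\|\phi\|_\flat .
\end{equation}
In $\Tr(\phi GQ)=\int Q(x)\langle\pt_x,\phi G\pt_x\rangle dx$ we may replace the factor $Q(x)$ by $\chi(x)$. The error is at most $\|Q-\chi\|_1\|A_\tau^{-1}\|\|b\pt_0\|\|b\phi\pt_0\|$, which is acceptable. Let $G_1=(p_\tau-1)^{-1}$, $k=G_1\pt_x$ and $k'=(\phi G_1)^*\pt_x$. Two applications of the resolvent identity give
$$
\langle\pt_x,\phi G\pt_x\rangle=\int\frac\phi{p_\tau-1}\dd\xi+\langle k',(Q-1)k\rangle+\langle(\bar Q-1)k',G(Q-1)k\rangle .
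$$
Integrate over $\Omega$. By Lemma~\ref{hankel}, the last two terms contribute $O(i^C\tau^{-1}\delta\tn b^2\tn{G_1}\tn{\phi G_1})$. We have $\tn b\lesssim i^C$, $\tn{G_1}\lesssim i^C\tau^{-2}$ and $\tn{\phi G_1}\lesssim i^C\tau^{-2}\|\phi\|_\flat$. This proves \eqref{szego}.

Since $X$ is complex linear and annihilates $\partial_j\log p_\tau$, we have $\partial_\tau\cD(p_\tau,Q)=\frac1\pi\Im X(r_\tau)$. By \eqref{dbar} and \eqref{szego}, $|\cD(p_\tau,Q)-\cD(p^\flat,Q)|\lesssim i^C\delta\tau$.

Now interpolate linearly between $\log p^\flat$ and $\log p'^\flat$. The resulting variation $\phi$ of $\log p_\tau$ is supported in the support of $\pi_i^\pm$, so $\|\phi\|_\flat\lesssim i^C\eps_i^c$. The difference in (i) is therefore $O(i^C\delta(\tau+\tau^{-5}\eps_i^c))$, and we optimize in $\tau$. For (ii), take $\phi=1$. The proof of \eqref{szego} applies directly to $qe^{i\pi/4}$, with $\tau\asymp1$ and the measure $\mm$.
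\end{proof}

We put $[f]_j=\inf_{t\in\R}\sum_{k\le2}\|b\,(x_j-t)^kf\|$, with $b$ belonging to the symbol under consideration. We also put
$$
\|\psi\|_*=\max_{j\le N,\ k\le2}\|\min(1,|\xi_j|)^k\partial_j^k\psi\|_{L^4(\mm)} .
$$

\begin{lemma}\label{lap}
Let $p$ have stage $i_0$. Let $G^\flat$ be the resolvent of its model for $(j,i,\pm)$, and let $\varphi=\zeta^\pm_{2T_i}(\xi_j)$.
\begin{enumerate}
\item[(i)] We have $|\langle f',G^\flat f\rangle|\lesssim I^C[f]_j[f']_j$.
\item[(ii)] If $\varphi f=f$, then $|\langle f',Gf\rangle|\lesssim I^C[f]_j\bigl([\varphi f']_j+\|v^{1/2}G^*f'\|\bigr)$.
\item[(iii)] For every $f$, $\ \|v^{1/2}Gf\|+\|v^{1/2}G^*f\|\lesssim\sum_{l,\pm}(l+i_0)^C[\pi_l^\pm f]_{j(l)}$.
\item[(iv)] For all $x,x'$, $\ |\langle\psi'\pt_{x'},G\psi\pt_x\rangle|\lesssim(1+i_0)^C\omega\|\psi\|_*\|\psi'\|_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\hat f=e^{-it\xi_j}a$ and $\overline{\hat f'}=e^{it'\xi_j}a'$, and suppose first that $t'\ge t$. Regard $H=\langle f',G^\flat f\rangle$ as a function of $(p^\flat,a,a')$. Translating all three by $he_j$ multiplies $H$ by $e^{-i(t'-t)h}$.

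Let $H(\tau)$ be its value at $(p_\tau,\,a+i\tau\partial_ja,\,a'+i\tau\partial_ja')$. Then $\partial_\tau H-(t'-t)H$ consists of three terms. One contains $r_\tau$ and two factors $A_\tau^{-1}$. The others contain $\tau\partial_j^2a$ or $\tau\partial_j^2a'$ and one such factor. All are $O(I^C[f]_j[f']_j)$ for suitable $t,t'$. Integrating the derivative of $e^{-(t'-t)\tau}H(\tau)$ over $0<\tau<cI^{-C}$ proves the claim.

If $t'<t$, write $G^\flat=G^{\flat*}+2i\Im G^\flat$. The first term is covered by the previous case. The second is covered by the case $t=t'$ and Cauchy--Schwarz, since $\Im G^\flat\le0$.

(ii) Since $p=p^\flat$ on the support of $\varphi$, we have
\begin{equation}\label{param}
Gf=\varphi G^\flat f+G[Q,\varphi]G^\flat f .
\end{equation}
Apply (i), \eqref{ward}, \eqref{schur} and \eqref{mu}.

(iii) The same estimates, applied to \eqref{param} and to its analogue for $G^*$, give $\|v^{1/2}Gf\|+\|v^{1/2}G^*f\|\lesssim I^C[f]_j$ when $\varphi f=f$. Now decompose $f=\sum\pi_l^\pm f$.

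(iv) By \eqref{dom} and H\"older's inequality, $[\pi_l^\pm\psi\pt_x]_{j(l)}\lesssim l^C\eps_l^c\sqrt\omega\,\|\psi\|_*$. Likewise $[\varphi\psi'\pt_{x'}]_j\lesssim i^C\sqrt\omega\,\|\psi'\|_*$. Combine (ii), (iii) and \eqref{tail}.
\end{proof}

\section{Comparison with the one-way models}\label{sec4}

We now show that adding absorption in one sector has nearly the same effect on $p$ as on its model. In the setting of Lemma~\ref{model}, let
$$
\mathcal E_i^\pm=\cD(p,Q)-\cD(p',Q)-\cD(p^\flat,Q)+\cD(p'^\flat,Q).
$$
Let $\Delta_i(Q)$ be the maximum of $\int\|Q-Q(\cdot-y)\|_1\,d|\check\theta|(y)$ over the one-dimensional factors $\theta$ of $\Theta_i^\pm$. We always have $\Delta_i(Q)\lesssim i^C\delta_0$.

\begin{proposition}\label{rotation}
We have $|\mathcal E_i^\pm|\lesssim i^C\eps_i\,\omega\,\Delta_i(Q)$.
\end{proposition}

\begin{proof}
Write $R=R_i^\pm$, $\Theta=\Theta_i^\pm$, $\mathbf p=\operatorname{diag}(p,p'^\flat)$ and $\mathbf p'=\operatorname{diag}(p',p^\flat)$. Where $\Theta=0$ we have $\mathbf p=\mathbf p'$. Where $0<\Theta<1$, all four symbols coincide. Where $\Theta=1$, the rotation exchanges the entries of $\mathbf p$, and $p=p^\flat$, $p'=p'^\flat$. Hence $R^*\mathbf pR=\mathbf p'$. The volume terms in $\mathcal E^\pm_i$ cancel, and
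$$
\mathcal E_i^\pm=\cN(\mathbf p',R^*QR)-\cN(\mathbf p',Q)=-\frac1\pi\Im\int_0^1\Tr(EG_t)\,dt,
$$
where $E=R^*[Q,R]$ and $G_t=(\mathbf p'-Q-tE)^{-1}$. It suffices to consider $t\le\frac12$. Indeed, conjugation by $R$ interchanges the two halves of the path, with $\mathbf p$ and $R^*$ in place of $\mathbf p'$ and $R$.

For $t\le\frac12$ we have $-\Im(Q+tE)\ge v/2$, and so $\|v^{1/2}G_tv^{1/2}\|\le2$. By \eqref{schur}, $|\langle h',Eh\rangle|\lesssim L_i^2\|v^{1/2}h\|\|v^{1/2}h'\|$. The identity $G_t=G_0+tG_0EG_0+t^2G_0EG_tEG_0$ then yields
\begin{equation}\label{Gt}
|\langle f',G_tf\rangle|\lesssim|\langle f',G_0f\rangle|+L_i^4\,\|v^{1/2}G_0f\|\,\|v^{1/2}G_0^*f'\| .
\end{equation}
The resolvent $G_0$ is diagonal, and Lemma~\ref{lap} applies to each of its entries.

Write $\Theta=\prod\theta_l$ and expand $R$ in powers of $\Theta$. We use
\begin{gather*}
[Q,\Theta^k]=\sum_{k'+k''=k-1}\ \sum_l\Theta^{k'}\theta_{<l}\,[Q,\theta_l]\,\theta_{>l}\Theta^{k''},\\
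[Q,\theta_l]=\iint\bigl(Q(x)-Q(x-y)\bigr)\,|\pt_x\rangle\langle\pt_{x-y}|\,dx\,d\check\theta_l(y).
\end{gather*}
This represents $E$ as an integral of rank one forms $|\psi\pt_x\rangle\langle\psi'\pt_{x'}|$, with total weight $O(i\Delta_i(Q))$. The multipliers $\psi,\psi'$ have two derivatives in each coordinate bounded by $i^Ck^C$, and these factors are summable against $(\pi/2)^k/k!$. Between them, $\psi$ and $\psi'$ contain all factors of $\Theta$ but one. So the product of the measures of their supports is $O(i^C\eps_i^{20})$, for both $\mm$ and $\mm^\flat$. By \eqref{Gt} and Lemma~\ref{lap},
$$
|\Tr(EG_t)|\lesssim i^CL_i^4\,\eps_i^5\,\omega\Delta_i(Q)\lesssim i^C\eps_i\,\omega\Delta_i(Q).\qedhere
$$
\end{proof}

As the stage tends to infinity, $\alpha\to\pi/4$ almost everywhere, and $\cD$ converges by dominated convergence and trace norm continuity. Therefore
\begin{equation}\label{telescope}
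\cD(q,Q)=\cD(qe^{i\pi/4},Q)+\sum_{i,\pm}\bigl(\cD(p^\flat,Q)-\cD(p'^\flat,Q)+\mathcal E_i^\pm\bigr).
\end{equation}

\section{A bilinear estimate}\label{sec5}

To make the errors in \eqref{telescope} small, we shall average $Q$ in the first few coordinates. This may change $Q$ by as much as $\delta_0$ in $L^1$. The next result shows that the effect on the determinant is nevertheless negligible.

\begin{proposition}\label{bilinear}
Let $Q$ be admissible and $G=(q-Q)^{-1}$. Fix $j$ and $\kappa>0$. Suppose that $\nu\in L^1\cap L^\infty$ satisfies
$$
\|\nu\|_1\lesssim\delta_0,\qquad\hat\nu=0\ \text{ for }|\eta_j|\le\kappa,\qquad\int|\hat\nu|^2e^{-|\eta|^2/16}\dd\eta=o(\delta_0).
$$
Then $\Tr(\nu G)=o(\delta)$.
\end{proposition}

\begin{proof}
For ease of notation let $j=1$, and write $\xi=(\xi_1,\xi')$. Let $m$ be a large fixed integer, to be chosen at the end.

\emph{Step 1: localization.} Let $\Psi=\zeta_T(\xi_1)\zeta(\ell/T)\prod_{l=2}^m\zeta(\xi_l/T)$. Then $\|\Psi\|_*\lesssim1$, and $\|1-\Psi\|_*\to0$ as $T\to\infty$, uniformly in $N$. By Lemma~\ref{lap}(iv), we may replace $G$ by $\Psi G\Psi$ with $T$ fixed. We then partition the range of $\xi_1$ into intervals of length at most $\kappa/10$. In view of the support of $\hat\nu$, it suffices to prove that $\Tr(\nu F)=o(\delta)$ for
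$$
F=\psi G\tilde\psi .
$$
Here $\psi,\tilde\psi$ are fixed smooth compactly supported functions of $(\xi_1,\dots,\xi_m,\ell)$. Their $\xi_1$-supports lie in disjoint compact intervals $J,\tilde J$ which do not contain $0$. From now on constants may depend on these data.

\emph{Step 2: first order equations.} Let $q=1$ on the sphere $|\xi|^2=r_0$. Choose a smooth function $h$ with $h(r)=\pm\sqrt{r_0-r}$ whenever this value is near $J$. We take $h$ affine outside a bounded interval, with $-1/(2h')$ in a small neighbourhood of $J$ everywhere. Choose $\tilde h$ in the same way for $\tilde J$. The ranges of $h'$ and $\tilde h'$ are then separated.

We have $(\xi_1-h(|\xi'|^2))\psi=(q-1)\psi_1$, where $\psi_1$ is a smooth function of the same variables with the same support. Choose $\tilde\varphi(\xi_1)$ smooth and compactly supported, equal to $1$ on $\tilde J$ and to $0$ on $J$. Since $(q-1)G=1+(Q-1)G$ and $G=q^{-1}+q^{-1}QG$, we get
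\begin{equation}\label{first}
\bigl(D_1-h(|D'|^2)\bigr)F=\psi_1S,\qquad S=[Q,\tilde\varphi]q^{-1}\tilde\psi+(Q-1)q^{-1}QG\tilde\psi .
\end{equation}
Likewise $F(D_1-\tilde h(|D'|^2))=\tilde S\tilde\psi_1$. As $G$ has a symmetric kernel, all estimates for $S$ have transposed versions for $\tilde S$. The operators $F,S,\tilde S$ are Hilbert--Schmidt.

For an operator with kernel $Y(x,y)$, put $\rr Y(x)=\sup_t\|Y(x,(t,\cdot))\|_{L^2(\R^{N-1})}$. We claim that, for $C^3$ functions $a,\tilde a$ of $(\xi_1,\dots,\xi_m,\ell)$,
\begin{equation}\label{rows}
\int\rr(aF\tilde a)\,\rr S\,dx\lesssim\delta\,\|a\|_{C^3}\|\tilde a\|_{C^3},
\end{equation}
with the norms taken on a fixed bounded set. Normalize these norms to $1$. Let $Y$ be either $aF\tilde a=a\psi q^{-1}QG\tilde\psi\tilde a$ or $q^{-1}QG\tilde\psi=(G-q^{-1})\tilde\psi$.

For $k\in L^2(\R^{N-1})$, the vector $f=\tilde\psi\tilde a(\pt_t\otimes k)$ lies in one fixed sector and satisfies $[f]_1\lesssim\|k\|$. So Lemma~\ref{lap}(ii),(iii) gives $\rr Y\lesssim\sqrt\omega$.

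We apply the same lemma to $f'=\bar Qa'\pt_x$, with $a'=\overline{a\psi}/q$ or $a'=1/q$. Using Leibniz's rule and Lemma~\ref{hankel},
$$
\Bigl(\int_{\Omega^c}[\pi_l^\pm f']_{j(l)}^2\,dx\Bigr)^{1/2}\lesssim\sum_{k+k'\le2}\bigl\|b\,(\partial_{j(l)}^k\pi_l^\pm)\,\bar Q\,(\partial_{j(l)}^{k'}a')(1-\chi)\bigr\|_2\lesssim l^C\eps_l^c\sqrt\delta .
$$
Similarly $\int_{\Omega^c}[\varphi f']_1^2\,dx\lesssim\delta$. Hence $\int_{\Omega^c}(\rr Y)^2\lesssim\delta$. Finally, $\int\rr([Q,\tilde\varphi]q^{-1}\tilde\psi)\,dx\lesssim\sqrt\omega\,\delta_0$. Since $|Q-1|\le1-\chi+|Q-\chi|$, the claim \eqref{rows} follows.

\emph{Step 3: a positive commutator identity.} Let $\Phi(\xi,\eta)$ be the Fourier kernel of $F$ at $(\xi,\xi-\eta)$. Then $\Tr(\nu F)=\iint\hat\nu(-\eta)\Phi\dd\xi\dd\eta$. Let $\Sigma$ be the corresponding kernel of $\psi_1S-\tilde S\tilde\psi_1$. Subtracting the two first order equations gives
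$$
(\eta_1-E)\Phi=\Sigma,\qquad E=h(|\xi'|^2)-\tilde h(|\xi'-\eta'|^2).
$$

Let $\gamma=(\partial_{\xi_2}E,\dots,\partial_{\xi_m}E)$, which is bounded on the support of $\Phi$. We decompose $\{\gamma\ne0\}$ by cutoffs
$$
c=\beta_l(\gamma/\rho)\,\beta\bigl((\xi_l-t)/(c_0\rho)\bigr).
$$
Here $\rho\lesssim1$ is dyadic and $2\le l\le m$. The function $\beta_l$ is smooth and supported where $|\gamma|\le2$ and $|\gamma_l|\gtrsim1$. The second factor runs through a partition of unity in $\xi_l$. There are $O(1/\rho)$ cutoffs for each $\rho$.

Fix one of them, and let $\xi''$ denote the variables other than $\xi_1,\xi_l$. Put
$$
\mathcal I=(2\pi)^{-N-2}\iint\Bigl|\iint c\,\Phi\,d\xi_1d\xi_l\Bigr|^2d\xi''\dd\eta .
$$
Expand the square, and write the second point as $\xi+k$ with $k\in\operatorname{span}(e_1,e_l)$. Suppressing $\eta$, we have
$$
\bigl(E(\xi)-E(\xi+k)\bigr)\Phi(\xi)\overline{\Phi(\xi+k)}=\Phi(\xi)\overline{\Sigma(\xi+k)}-\Sigma(\xi)\overline{\Phi(\xi+k)} .
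$$
Therefore
\begin{equation}\label{mor}
\mathcal I=\frac2{(2\pi)^2}\Re\ \mathrm{p.v.}\!\iiint\frac{c(\xi)c(\xi+k)}{E(\xi)-E(\xi+k)}\,\Phi(\xi)\overline{\Sigma(\xi+k)}\,dk\dd\xi\dd\eta ,
\end{equation}
with the principal value taken in $k_l$.

We estimate the part of \eqref{mor} containing $S$; the other part is its transpose. The variable $k$ is bounded on the support of the integrand. If $c_0$ is small, the divided difference $e=(E(\xi)-E(\xi+k))/k_l$ satisfies $|e|\gtrsim\rho$ there. Let $\tilde\xi=\xi-\eta$. On this support, $c(\xi)c(\xi+k)\psi_1(\xi+k)/e$ is an integral of products
$$
a(\xi)\,\tilde a(\tilde\xi)\,e^{iy\cdot k},
$$
and the total mass, weighted by $\|a\|_{C^3}\|\tilde a\|_{C^3}$, is $O(\rho^{-A})$. The exponent $A$ \emph{does not depend on $m$}.

To see this, note that $\gamma$ is the difference of a function of $\xi$ and a function of $\tilde\xi$. So Fourier inversion of $\beta_l$ separates the variables in $\beta_l(\gamma/\rho)$, and each derivative costs one factor $\rho^{-1}$. Dependence on $k$ is separated by Fourier inversion in two variables. Finally, $1/e$ agrees on the support with $\rho^{-1}H(e/\rho)$ for a fixed smooth $H$. Here $e$ is a smooth function of the five bounded variables $\xi_l$, $\tilde\xi_l$, $|\xi'|^2-N$, $|\tilde\xi'|^2-N$, $k_l$, and we use Fourier inversion in these.

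For one such product, integration in $k$ against $e^{iy\cdot k}/k_l$ and Plancherel's theorem give a constant multiple of
$$
\iint(aF\tilde a)(x,\tilde x)\,\overline{S(x,\tilde x)}\ \pt_0(x_1-\tilde x_1+y_1)\operatorname{sgn}(x_l-\tilde x_l+y_l)\,dx\,d\tilde x .
$$
This is bounded by the left side of \eqref{rows}. The same bound holds for the truncated principal values, whose Fourier transforms are uniformly bounded. We conclude that $\mathcal I\lesssim\rho^{-A}\delta$.

\emph{Step 4: summation.} For fixed $\eta$, let $V(\eta)$ be the Lebesgue measure, multiplied by $(2\pi)^{2-N}$, of the projection of the support of $c\Phi$ to the variables $\xi''$. On this support both $\ell(\xi)$ and $\ell(\xi-\eta)$ are bounded. Hence $|\xi-\eta/2|^2\le N+C-|\eta|^2/4$, and $V\lesssim\omega e^{-|\eta|^2/8}$.

Also $\gamma_l=2h'\xi_l-2\tilde h'(\xi_l-\eta_l)$, and $|h'-\tilde h'|\gtrsim1$. So $|\gamma|\lesssim\rho$ forces $(\xi_2,\dots,\xi_m)$ to lie within $O(\rho)$ of the line spanned by $(\eta_2,\dots,\eta_m)$. This gives $V\lesssim\omega\rho^{m-3}$, and it shows that $\gamma\neq0$ almost everywhere. Taking the geometric mean of the two bounds and using Cauchy--Schwarz,
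$$
|\Tr(\nu F)|\lesssim\sum_\rho\rho^{-1}\bigl(\rho^{(m-3)/2}\,o(\delta)\bigr)^{1/2}\bigl(\rho^{-A}\delta\bigr)^{1/2}.
$$
For $m>2A+7$ this is $o(\delta)$.
\end{proof}

\begin{corollary}\label{equi}
Let $z$ stay in a compact subset of $\{\Im z<0\}$, and let $\sigma_N-\sigma_N'\to0$. Then
$$
\cD(\sigma_N/g_s,\chi+zw)-\cD(\sigma_N'/g_s,\chi+zw)=o(\delta).
$$
\end{corollary}

\begin{proof}
Fix $n$ and $R\ge1$. Let $Q_0=\chi+zw$, and let $Q_j$ be the average of $Q_{j-1}(\cdot-te_j)$ over $0\le t\le R$. By \eqref{transl}, for large $N$ the functions $Q_0,\dots,Q_n$ are admissible with a constant independent of $n$ and $R$.

Split $Q_j-Q_{j-1}=\nu_1+\nu_2$, where $\hat\nu_1=\zeta(\eta_j/\kappa)(\hat Q_j-\hat Q_{j-1})$. Then $\nu_1$ is the convolution of $Q_{j-1}$ with a fixed measure on the $j$-th axis. This measure has integral zero, total variation $O(R\kappa)$ and finite second moment. So \eqref{transl} gives $\|\nu_1\|_1\lesssim(R\kappa+o(1))\delta_0$. By \eqref{slow}, Proposition~\ref{bilinear} applies to $\nu_2$.

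We differentiate $\cD$ along the segment from $Q_{j-1}$ to $Q_j$, use Lemma~\ref{lap}(iv) for $\nu_1$, and finally let $\kappa\to0$. This shows that $\cD(q,Q_n)=\cD(q,Q_0)+o(\delta)$.

Now apply \eqref{telescope} to $Q_n$. By Lemma~\ref{model}(i), Proposition~\ref{rotation} and \eqref{tail}, the terms with $i>n$ contribute an arbitrarily small multiple of $\delta$ if $n$ is large, independently of $R$. For $j\le n$, \eqref{transl} gives $\|\partial_jQ_n\|_1\lesssim\delta_0/R$. So the errors $\mathcal E_i^\pm$ with $i\le n$ contribute at most $C_n\delta/R$. The remaining terms change by $o(\delta)$ when $\sigma_N$ is replaced by $\sigma_N'$, by Lemma~\ref{model}(ii). Let $N\to\infty$, then $R\to\infty$, then $n\to\infty$.
\end{proof}

\section{The counting function and Gaussian traces}\label{sec6}

In this section we return to real potentials. Let
$$
K_s(x)=g_s^{1/2}(\chi+xw)g_s^{1/2},\qquad W(s,\sigma)=|\Omega|\int1_{\{g_s>\sigma\}}\dd\xi=e^{-s}W(0,\sigma),
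$$
where $x\in[-1,1]$ is a real parameter. For fixed $x_0\in(0,1)$, put
$$
E_\pm(s,\sigma)=\frac1{x_0}\int_0^{x_0}n(K_s(\pm x)>\sigma)\,dx-W(s,\sigma).
$$

\begin{lemma}\label{real}
If $\sigma_N-\sigma_N'\to0$, then $E_\pm(s,\sigma_N)-E_\pm(s,\sigma_N')=o(\delta)$.
\end{lemma}

\begin{proof}
The Fredholm determinant $\det(1-K_s(z)/\sigma)$ has only real zeros $z_k$. Its logarithmic derivative is $H(z)=\sum(z-z_k)^{-1}=-\Tr(wG)$. Lemma~\ref{lap}(iv) gives $|H(-i)|\lesssim\delta$, and in particular $\sum(1+z_k^2)^{-1}\lesssim\delta$. For real $x\neq z_k$ and $y>0$,
$$
\cN(q,\chi+(x-iy)w)-n(K_s(x)>\sigma)=\frac1\pi\sum_k\arctan\frac y{z_k-x}.
$$
Since $|\arctan t-t/(1+t^2)|\lesssim t^2/(1+t^2)$, the right side is $O(y|H(x-iy)|)$. Comparing $H(x-iy)$ with $H(-i)$ term by term, we get
$$
\int_{-1}^1y|H(x-iy)|\,dx\lesssim\delta\,y\log(2/y)\qquad(0<y<1).
$$
Apply Corollary~\ref{equi} for fixed $y$, and then let $y\to0$.
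\end{proof}

\begin{lemma}\label{sum}
If $f(0)=0$ and $f'\in C_c^\infty(0,\infty)$, then $\bigl|\frac d{ds}\bigl(e^s\Tr f(K_s(x))\bigr)\bigr|\lesssim\delta/N$.
\end{lemma}

\begin{proof}
We compute at $s=0$; other bounded values only change constants. Write $K=K_0(x)$ and $Y=(K-z)^{-1}$, and let $\Phi(s)=\Tr((K_s(x)-z)^{-1}+1/z)$. Put
$$
\beta_j=\partial_j\log g^{1/2}=-D_j(\theta+|D|^{-2}),\qquad\theta=u'(\ell)/2 .
$$
Translating $g$ by $he_j$ conjugates $K$ by $e^{-ihx_j}$, and the derivative of $K$ in $h$ is $\beta_jK+K\beta_j$. Differentiating $\Tr D_j(Y+1/z)$ in $h$ gives
$$
\Phi=\Tr D_j(Y\beta_j+\beta_jY+2zY\beta_jY)\qquad\text{for each }j.
$$
Differentiating in $s$ gives $\Phi'=-\frac2N\sum_j\Tr D_j\beta_j(Y+zY^2)$. Hence
$$
\Phi'+\Phi=\frac zN\sum_j\Tr[Y,D_j][Y,\beta_j].
$$

For a multiplier $a$, the square of $\|[K,a]\|_2$ is the integral of
$$
|(\hat\chi+x\hat w)(\eta)|^2\,g(\xi)g(\xi+\eta)\,|a(\xi+\eta)-a(\xi)|^2 .
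$$
Put $X_j=[K,D_j]$. By \eqref{decay} and $\|w\|_2^2\lesssim\delta_0$, the five quantities
$$
\sum_j\|X_j\|_2^2,\quad\sum_j\|[K,D_j|D|^{-2}]\|_2^2,\quad\|[K,|D|^2]\|_2^2,\quad\Bigl\|\sum_j[X_j,D_j]\Bigr\|_2^2,\quad\|[K,\theta]\|_2^2
$$
are $O(\delta)$. The term $D_j|D|^{-2}$ in $\beta_j$ is handled by Cauchy--Schwarz. For the other term, write $[Y,D_j\theta]=[Y,D_j]\theta+D_j[Y,\theta]$, where $\theta$ is bounded. Then use
$$
\sum_j[Y,D_j]D_j=-\tfrac12Y\Bigl([K,|D|^2]+\sum_j[X_j,D_j]\Bigr)Y+\sum_jYX_jYX_jY .
$$
We pair the first part with $[Y,\theta]$ in Hilbert--Schmidt norm and the second in operator norm. The result is $|\Phi'+\Phi|\lesssim|z||\Im z|^{-4}\delta/N$. The Helffer--Sj\"ostrand formula completes the proof.
\end{proof}

Fix $\phi\ge0$ in $C_c^\infty(e^{-1/(M+1)},1)$ with $\int\phi=1$. Define the relative deficits
$$
d(s,\sigma)=1-\frac{n(K_s(0)>\sigma)}{W(s,\sigma)},\qquad\mathfrak d(\Omega)=\int\phi(\sigma)\,d(0,\sigma)\,d\sigma .
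$$
We have $\mathfrak d(\Omega)=1-W^{-1}\Tr f(K_0(0))$ with $f'=\phi W/W(0,\cdot)$, and the derivatives of $f$ are bounded uniformly in $N$. Dilating $\Omega$ by $t$ amounts to taking $s=-N\log t$. For $\frac12\le t\le2$, the ratio $\delta/W$ changes only by a bounded factor. So Lemma~\ref{sum}, applied to the dilated sets, gives
\begin{equation}\label{dil}
|\mathfrak d(t\Omega)-\mathfrak d(\Omega)|\lesssim|\log t|\,\delta/W\qquad(\tfrac12\le t\le2).
\end{equation}

Let $s(\sigma)$ be such that $g_{s(\sigma)}=\sigma$ on the sphere $|\xi|^2=N$. It is bounded on the support of $\phi$, and $W(s(\sigma),\sigma)=W$. We claim that
\begin{equation}\label{window}
\int\phi(\sigma)\,d(s(\sigma),\sigma)\,d\sigma=\mathfrak d(\Omega)+o(\delta/W).
\end{equation}
Indeed, apply Lemma~\ref{sum} with $f'$ supported in a short interval, and then Lemma~\ref{real}. This gives $E_\pm(s,\sigma)=e^{-s}E_\pm(0,\sigma)+o(\delta)$, uniformly. By monotonicity, $-E_+\le W(s,\sigma)\,d(s,\sigma)\le-E_-$. Moreover,
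$$
\int_0^\infty(E_+-E_-)(0,\sigma)\,d\sigma\le2x_0\Tr(g^{1/2}wg^{1/2})\lesssim x_0\delta .
$$
Letting $x_0\to0$ after $N\to\infty$ proves \eqref{window}.

Next, let $\Gamma(\xi)=|\xi|^{-2}e^{-|\xi|^2/(2M)}=\frac12\int_{1/M}^\infty e^{-t|\xi|^2/2}dt$, and put
$$
P_M(\Omega)=\frac{\Tr(\chi\Gamma\chi)^M}{|\Omega|\int\Gamma^M\dd\xi}.
$$
This quantity has a probabilistic meaning. Choose $x$ uniformly in $\Omega$. Choose times $t_1,\dots,t_M\ge1/M$ with joint density proportional to $(\sum t_i)^{-N/2}$, so that $t_i\to1/M$ in probability as $N\to\infty$. Then $P_M(\Omega)$ is the probability that a Brownian bridge from $x$ to $x$ of duration $\sum t_i$ lies in $\Omega$ at all the times $t_1+\dots+t_i$. Considering only the first step, we obtain
\begin{equation}\label{lower}
1-P_M(\Omega)\gtrsim\delta_0/|\Omega|=\delta/W .
\end{equation}

\begin{theorem}\label{bridge}
For each fixed $M\ge5$, as $N\to\infty$ and uniformly in $\Omega$,
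$$
1-\frac{n_L(\Omega,\log N)}W\ge(1-o(1))\bigl(1-P_M(\Omega)\bigr).
$$
\end{theorem}

\begin{proof}
The nonzero eigenvalues of $K_s(0)$ are those of $\chi g_s\chi$. Let $\sigma\in\operatorname{supp}\phi$, $s=s(\sigma)$ and $y=|\xi|^2-N$. The function $|\xi|^2(g_s-\sigma)$ is convex and strictly decreasing in $y$, and it vanishes at $y=0$. So, for some $c>0$,
$$
g_s-\sigma\ge c\,(N/|\xi|^2-1)\ge c\,(\log N-2\log|\xi|).
$$
By the min-max principle, $n_L\le n(K_s(0)>\sigma)$. Now \eqref{window} gives
\begin{equation}\label{a}
1-n_L/W\ge\mathfrak d(\Omega)-o(\delta/W).
\end{equation}

We next compare with $\Gamma$. Let $\Gamma_r$ be the value of $\Gamma$ on $|\xi|^2=r$. Put $n_r=n(\chi\Gamma\chi>\Gamma_r)$ and $W_r=(r/N)^{N/2}W$. We claim that
\begin{equation}\label{b}
1-n_r/W_r\le\mathfrak d(\Omega)+o(\delta/W)\qquad\text{uniformly for }|r-N|\le N^{3/4}.
\end{equation}
Dilate $\Omega$ by $\sqrt{r/N}$, so that the level sphere becomes $y=0$. Then $|\xi|^2$ times the dilated symbol $\Gamma-\Gamma_r$ is a positive multiple of $e^{-k_0y}-1-y/N$, where $k_0=r/(2MN)$. On the other hand, $u$ is convex, and it is linear near the level in question. So $|\xi|^2(g_s-\sigma)$ is at most a positive multiple of $e^{-ky}-1-y/N$, where $k=(1+o(1))/(2M+2)<k_0$. The function $(e^{-ky}-1+ky)/k$ is nonnegative and increasing in $k$. It follows that
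$$
\frac{k_0+1/N}{k+1/N}\,\bigl(e^{-ky}-1-y/N\bigr)\le e^{-k_0y}-1-y/N .
$$
Thus $n_r\ge n(K_s(0)>\sigma)$ for the dilated set. Now \eqref{window} and \eqref{dil} give \eqref{b}.

We have
$$
1-P_M(\Omega)=\int(1-n_r/W_r)\,d\Pi(r),
$$
where $\Pi$ is the probability measure proportional to $-W_r\,d(\Gamma_r^M)$. Its density is proportional to $r^{N/2-M}e^{-r/2}(1+2M/r)$. So $\Pi$ gives mass $1-o(1)$ to the interval $[r_-,r_+]$, where $r_\pm=N\pm N^{3/4}$. It remains to bound the two tails, with errors relative to $\delta$.

Let $h\ge0$ be nondecreasing with $h(t)\lesssim t^{M-1}$, and let $H(t)=\int_0^th$. Convexity gives
$$
0\le H(t)-H(t')-h(t')(t-t')\le(h(t)-h(t'))(t-t').
$$
Take for $t'$ an eigenvalue of $\chi\Gamma\chi$. Integrate in $t$ against the spectral measure of $\Gamma$ in the corresponding eigenfunction, and sum over an eigenbasis of $L^2(\Omega)$. This gives
\begin{align*}
0&\le|\Omega|\int H(\Gamma)\dd\xi-\Tr H(\chi\Gamma\chi)\le\Tr\bigl(\chi h(\Gamma)(1-\chi)\Gamma\chi\bigr)\\
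&=\frac12\iint|\hat\chi(\eta)|^2h(\Gamma(\xi))\bigl(2\Gamma(\xi)-\Gamma(\xi+\eta)-\Gamma(\xi-\eta)\bigr)\dd\xi\dd\eta
\lesssim\delta_0\|h(\Gamma)\|_{M/(M-1)}\|\Gamma\|_M .
\end{align*}
The norms are taken with respect to $\bar d\xi$, and we used $\|\partial_e^2\Gamma\|_M\lesssim\|\Gamma\|_M$.

The tail $r<r_-$ corresponds to $h=Mt^{M-1}1_{t>\Gamma_{r_-}}$. The tail $r>r_+$ corresponds to $M\min(t,\Gamma_{r_+})^{M-1}$ minus a nondecreasing function, and the latter may be dropped by the left inequality. In both cases $\|h(\Gamma)\|_{M/(M-1)}=o(\|\Gamma\|_M^{M-1})$. So the tails contribute at most $o(\delta/W)$.

Together with \eqref{b}, this gives $1-P_M\le(1-o(1))\,\mathfrak d(\Omega)+o(\delta/W)$. We conclude by \eqref{lower} and \eqref{a}.
\end{proof}

\section{The ball and the proof of the main results}\label{sec7}

Let $\mathsf b$ be the standard real Brownian bridge on $[0,1]$, and let $h_a(t)=at(1-t)/2$. The Cameron--Martin formula gives
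$$
\int_0^\infty ae^{-ay}\,\mathbb P(\mathsf b+h_a\le y)\,dy=ae^{-a^2/24}\int_0^\infty\mathbb E\bigl[e^{-a\int_0^1(y-\mathsf b)};\ \mathsf b\le y\bigr]dy .
$$
By the Feynman--Kac formula, the last integral is $\sqrt{2\pi}\,\Tr e^{-(-\frac12\partial_y^2+ay)}$, with the Dirichlet condition on the half-line. The eigenvalues of this operator are $2^{-1/3}a^{2/3}\alpha_n$. Hence
\begin{equation}\label{prob}
\cA(a)=\mathbb E\exp\bigl(-a\max(\mathsf b+h_a)\bigr).
\end{equation}
Since $\mathbb E\max\mathsf b=\sqrt{\pi/8}$, this proves the properties of $\cA$ stated in the introduction.

We keep the normalization $\lambda=\log N$, so that $a=N/R$. Let $n_\Delta$ be the number of Dirichlet eigenvalues of $-\Delta$ in $B_R$ below $N$.

\begin{proposition}\label{ball}
Let $N\to\infty$ and $a\to a_\infty\in[0,\infty]$. Then
$$
\liminf_{M\to\infty}\liminf_{N\to\infty}\frac{1-P_M(B_R)}{1-\cA(a)}\ge1,\qquad
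\limsup_{N\to\infty}\frac{1-n_\Delta/W}{1-\cA(a)}\le1 .
$$
\end{proposition}

\begin{proof}
The distance $y$ from a uniform point of $B_R$ to the boundary has density $a(1-y/R)^{N-1}$. Let $\mathsf B$ be the $N$-dimensional bridge, and let $\mathsf b$ be its outward radial component.

Suppose $0<a_\infty<\infty$. By the law of large numbers, $|\mathsf B(t)|^2/(2R)\to h_{a_\infty}(t)$ at the observation times. So the condition to lie in $B_R$ becomes $\mathsf b+h_{a_\infty}\le y$. Thus $P_M(B_R)$ converges to the right side of \eqref{prob}, with the maximum restricted to the times $i/M$. We then let $M\to\infty$.

If $a_\infty=0$, we note that the bridge is outside $B_R$ whenever $\mathsf b>y$. This gives $1-P_M\ge(1-o(1))\,a\,\mathbb E\max_i\mathsf b(i/M)$. The case $a_\infty=\infty$ follows from the finite case, since $P_M(B_R)$ increases with $R$. This proves the first inequality.

The second inequality is trivial if $a_\infty=\infty$. Otherwise put $\varrho=\sqrt NR=N^{3/2}/a$. We have to count the Bessel zeros $j_{\nu,n}<\varrho$, where $\nu\in\frac N2-1+\mathbb N_0$ has multiplicity
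$$
m(\nu)\prod_{\substack{0<j\le N/2-2\\ j\in N/2+\mathbb Z}}\Bigl(1-\frac{j^2}{\nu^2}\Bigr),\qquad m(\nu)=\frac{2\nu^{N-2}}{(N-2)!}.
$$
Let $S=\int_0^\varrho m$. Stirling's formula gives $S/W=(1+o(1))\sqrt{2\pi}\,a$.

Suppose $a_\infty>0$. For fixed $n$ we have $j_{\nu,n}=\nu+2^{-1/3}\alpha_n\nu^{1/3}+O(\nu^{-1/3})$, see \cite{O}. The product above tends to $e^{-a_\infty^2/24}$ for $\nu\sim\varrho$. So the $n$-th zeros contribute
$$
(1+o(1))\,S\,e^{-a^2/24}\exp(-2^{-1/3}a^{2/3}\alpha_n).
$$
Fatou's lemma gives $\liminf n_\Delta/W\ge\cA(a_\infty)$.

Finally, let $a_\infty=0$, and put $\mathcal G(\nu)=\frac1\pi\bigl(\sqrt{\varrho^2-\nu^2}-\nu\arccos\frac\nu\varrho\bigr)$. By the uniform bounds for the Bessel phase \cite{FLPS2}, for $0\le\nu<\varrho$ the function $J_\nu$ has at least
$$
\bigl\lfloor\mathcal G(\nu)+\tfrac14-C\varrho^2(\varrho^2-\nu^2)^{-3/2}\bigr\rfloor
$$
zeros in $(0,\varrho)$, with an absolute constant $C$. Fix $0<\eps<\frac14$. The correction term is at most $\eps$ unless $\varrho-\nu\le C_\eps\varrho^{1/3}$. In this exceptional range $\mathcal G$ is bounded and $\sum m(\nu)\lesssim_\eps a^{2/3}S=o(S)$.

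The multiplicity is at least $m(\nu)(1-N^3/\nu^2)$. This bound is negative for $0<\nu<N/2-1$. Replacing the multiplicity by $m(\nu)$ therefore costs $O(a^2W)=o(S)$, and
$$
n_\Delta\ge\sum_{0<\nu<\varrho}m(\nu)\bigl\lfloor\mathcal G(\nu)+\tfrac14-\eps\bigr\rfloor-o(S).
$$
Two integrations by parts give $\int_0^\varrho m\mathcal G=W$. The function $m\mathcal G$ is unimodal with maximum $O(S/\sqrt N)$, so $\sum m\mathcal G=W+o(S)$.

We claim that $\mathcal G(\nu)$ is asymptotically equidistributed modulo $1$ with respect to the weights $m(\nu)/S$. Outside the range $\eta\le N(1-\nu/\varrho)\le1/\eta$, the total weight is $O(\eta)+o(1)$. Inside this range, $\mathcal G'$ is monotone and $|\mathcal G'|\asymp_\eta N^{-1/2}$. For each fixed integer $k\ne0$, the Kusmin--Landau inequality \cite[Theorem 2.1]{GK} and partial summation bound $\sum m\,e^{2\pi ik\mathcal G}$ over this range by $O_\eta(\sqrt N\,m(\varrho))=O_\eta(aS)$. Weyl's criterion proves the claim.

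Consequently $n_\Delta\ge W-(\frac14+\eps+o(1))S$. Since $S/4\sim\sqrt{\pi/8}\,aW$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Jensen's inequality in Fourier space and the min-max principle give
\begin{equation}\label{jensen}
\lambda_k^L\le s^{-1}\log\lambda_k^s\le\log\lambda_k^1\qquad(0<s\le1).
\end{equation}
So it suffices to prove \eqref{main1} for $\loglap$ and \eqref{main2} for $-\Delta$. If one of them failed for some $\eps$ in arbitrarily large dimensions, we could scale to $\lambda=\log N$ and pass to a subsequence on which $a$ converges in $[0,\infty]$. For \eqref{main2}, this contradicts Proposition~\ref{ball}.

For \eqref{main1}, note that
$$
\Tr(\chi\Gamma\chi)^M=\int\prod_{i\in\mathbb Z/M}\chi(x_i)\,\check\Gamma(x_i-x_{i+1})\,dx ,
$$
where $\check\Gamma$ is positive and radially decreasing. By the Brascamp--Lieb--Luttinger inequality \cite{BLL}, this integral does not decrease when $\Omega$ is replaced by $B_R$. Thus $P_M(\Omega)\le P_M(B_R)$. Theorem~\ref{bridge} and Proposition~\ref{ball}, with $M$ large, give a contradiction.
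\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By assumption $a_k$ is bounded. Put $x=\frac N2(\lambda_k^L(\Omega)-w_k)$. At $\lambda=\lambda_k^L(\Omega)$ we have $W=ke^x$ and $a=a_ke^{-x/N}$. Letting $\lambda\downarrow\lambda_k^L(\Omega)$ in \eqref{main1}, we get
$$
1-e^{-x}\ge(1-\eps)\bigl(1-\cA(a_ke^{-x/N})\bigr).
$$
In particular $x>0$. For the ball we have $n_L<k$ at $\lambda=\lambda_k^L$. So \eqref{main2} gives the reverse inequality with $1+\eps$, and $x$ is bounded in this case.

For bounded $x$, the ratio $(1-\cA(a_ke^{-x/N}))/(1-\cA(a_k))$ tends to $1$. Hence $x\ge(1-o(1))\log(1/\cA(a_k))$ for every $\Omega$, with asymptotic equality for the ball. The same argument applies to $s^{-1}\log\lambda_k^s$.
\end{proof}

\end{document}
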